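\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Towers and first order truth in the subgroups of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every first order formula $\phi(\bar x)$ there is an integer $n$ with the following property. For any tuple $\bar a$ in any free group there are $n$ elements such that the truth of $\phi(\bar a)$ in a non abelian subgroup $A$ containing $\bar a$ depends only on which of these elements lie in $A$, and on which of them are conjugate in $A$. In particular the truth value changes at most $2n$ times along any chain of subgroups. The proof rests on a uniform finiteness theorem for solutions of equations up to twists which do not enlarge the subgroup they generate.
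\end{abstract}

\section{Introduction}

Our starting point is the paper of Louder, Perin and Sklinos \cite{LPS}, where hyperbolic towers are used to compare the types realized in different models of the theory $T_{fg}$ of non abelian free groups. We make this comparison for all the subgroups of a free group at once.

The solution of Tarski's problem by Sela and by Kharlampovich and Myasnikov, together with Perin's converse, tells us when nothing changes:

\begin{theorem}\cite{Sel6,KM,Perin}\label{Tarski}
A non abelian subgroup of a finitely generated free group is elementary if and only if it is a free factor.
\end{theorem}

Every other inclusion changes the type of some tuple. For instance, an element realizes the generic type $p_0$ in a subgroup exactly when it is primitive there \cite{Pillay}. For a fixed tuple $\bar a$ there are finitely many possibilities: by Takahasi's theorem \cite{Takahasi}, every subgroup containing $\bar a$ has a free factor which contains $\bar a$ and belongs to a certain finite list. However, the length of this list is unbounded as $\bar a$ varies.

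Bounds which do not depend on the parameters lie much deeper. The basic one is Sela's theorem that a parametric system of equations has boundedly many rigid and strictly solid families of solutions \cite{Sel3}, on which his proofs of quantifier elimination and of stability rely. It treats one group at a time. A solution is discarded as flexible because of auxiliary elements which a subgroup need not contain, so each subgroup may have exceptional solutions of its own. This leaves the following question.

\begin{question}
How much must one know about a subgroup $A$ to decide whether $A\models\phi(\bar a)$? Is the amount bounded in terms of $\phi$ alone?
\end{question}

We show that it is, and that only two kinds of information are needed.

\begin{definition}
Let $\bar a$ be a tuple in a free group $G$. A set $B\subseteq G$ is a test set for $\phi(\bar a)$ if two non abelian subgroups $A,A'$ containing $\bar a$ give $\phi(\bar a)$ the same truth value whenever
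\begin{itemize}
\item $A\cap B=A'\cap B$, and
\item two elements of this set are conjugate in $A$ if and only if they are conjugate in $A'$.
\end{itemize}
\end{definition}

\begin{theorem}\label{Main}
For every formula $\phi(\bar x)$ in the language of groups there is $n=n(\phi)$ such that, for every tuple $\bar a$ in every free group, $\phi(\bar a)$ has a test set with at most $n$ elements.
\end{theorem}

The subgroups are arbitrary, and the bound depends neither on their ranks nor on $\bar a$. Recall that a subgroup is \emph{root closed} if it contains all the roots of its elements.

\begin{corollary}\label{Cor}
Let $\phi$ and $n$ be as above, and let $\bar a$ be a tuple in a non abelian free group $G$. Consider only non abelian subgroups containing $\bar a$.
\begin{enumerate}
\item[(i)] Along any chain of subgroups, the truth value of $\phi(\bar a)$ changes at most $2n$ times.
\item[(ii)] There is a subgroup $K$, generated by $\bar a$ and at most $2n+2$ further elements, such that all the subgroups between $K$ and $G$ give $\phi(\bar a)$ the same truth value.
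\item[(iii)] For root closed $A$, the truth value depends only on the intersection of $A$ with a set of at most $n+n^2$ elements. If $\gen{\bar a}$ is non abelian, there are at most $2^{n+n^2}$ minimal root closed subgroups satisfying $\phi(\bar a)$.
\item[(iv)] If $\phi(x)\in p_0$ and $a\neq1$, there is a set of at most $n$ elements outside $\gen a$ which meets every subgroup in which $\phi(a)$ fails.
\end{enumerate}
\end{corollary}

When $\phi$ asserts that a system of equations has a solution, (iii) is a purely algebraic statement, a form of Takahasi's theorem which is uniform in the coefficients. Statement (i) is false for chains of arbitrary models of $T_{fg}$, so it is not a formal consequence of stability and quantifier elimination. Also, conjugacy cannot be removed from the definition of a test set. Both facts are explained at the end of the paper.

Sections \ref{Nonstandard} and \ref{Towers} set up the nonstandard free groups and the towers we work with, and state the results we quote. In Section \ref{Elementary} we prove that a subgroup of a saturated model is elementary as soon as every tuple is a specialization of a tuple in a tower over it. This extends to infinitely generated groups the implication from towers to elementary embeddings used in \cite{LPS}.

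Section \ref{Taut} contains the main new argument. We take five indiscernible solutions of a system of equations, and let the alternating group act on the JSJ decomposition of the group they generate. The descent through smaller and smaller scales is modelled on \cite{Sel3}, and permutations of copies of a tower were used for another purpose in \cite{SklFields}. The closest earlier statement we know concerns the single equation $[x_1,y_1]\cdots[x_g,y_g]=a$, whose solutions are counted up to fractional Dehn twists by Bestvina and Feighn \cite{BF}, following Sela.

In Section \ref{Tests} we combine these results to prove Theorem \ref{Main}.

\section{Nonstandard free groups}\label{Nonstandard}

We use the following facts about $T_{fg}$. It is stable \cite{Sel8}, and every formula is equivalent to a Boolean combination of $\forall\exists$ formulas \cite{Sel5,Sel6}. It eliminates $\exists^\infty$ \cite{SklFCP}, and proper definable subgroups are abelian \cite{PPST}. A basis of a free group is an independent set of realizations of $p_0$ \cite{Pillay}.

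Let $F$ be free of rank $2$, embedded in $\mathrm{SL}_2(\mathbb C)$ as a Schottky group. Fix a special elementary extension $\U$ of $(V_{\omega+\omega},\in,<)$, where $<$ is a well ordering, whose cardinality has uncountable cofinality. It is $\aleph_1$-saturated and has definable Skolem functions. Put $\F={}^*F$. By uniqueness of special models, elementarily equivalent infinite internal groups are isomorphic, and any elementary map between countable subsets extends to an isomorphism. In particular every non abelian internal subgroup of $\F$ is isomorphic to $\F$.

Finitely generated subgroups of $\F$ are limit groups. They are finitely presented, their abelian subgroups are finitely generated, their maximal abelian subgroups are malnormal, and there is no infinite sequence of proper epimorphisms between them \cite{Sel1,CG}. They have the \emph{big powers property}: if the $u_j$ are non trivial and $b_ju_{j+1}b_j^{-1}$ does not commute with $u_j$ for $1\le j<k$, then $b_0u_1^nb_1\cdots u_k^nb_k\neq1$ for large $n$.

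\subsection{Sizes}

The group $\F$ acts on its internal Cayley tree. We write $|g|$ for the length of $g$ and $\|g\|$ for its translation length. We write $\alpha\preceq\beta$ if $\alpha\le k\beta$ for some standard $k$, and $\alpha\ll\beta$ if $k\alpha<\beta$ for all standard $k$.

The \emph{size} $s(K)$ of a finitely generated $K\le\F$ is the minimum, over the vertices of the tree, of the largest displacement by a generator. Up to standard factors it does not depend on the generators, and it equals $\|g\|$ for some $g\in K$. Two points which are moved $\preceq\lambda$ by each of two non commuting elements are at distance $\preceq\lambda$. Indeed they are close to both axes, and the overlap of the axes is at most the sum of the translation lengths.

\begin{lemma}\label{Scales}
If a $k$-generated subgroup of $\F$ has finitely generated subgroups of sizes $\lambda_0\gg\lambda_1\gg\dots\gg\lambda_r>0$, then $r\le4k$.
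\end{lemma}

\begin{proof}
For $g\neq1$, the numbers $\|g\|$ and $\log|\mathrm{tr}\,g|$ agree up to standard factors. So there are $r$ traces whose absolute values have logarithms comparable to the infinite numbers $\lambda_0,\dots,\lambda_{r-1}$. In a non zero rational polynomial in these traces, one monomial dominates the others. Hence they are algebraically independent, and they lie in a field generated by $4k$ elements.
\end{proof}

\subsection{Twists and splittings}

Let $H\le\F$ be finitely generated. The inclusion extends to an internal morphism $f:{}^*H\to\F$. For $\sigma\in{}^*\Aut(H)$ we call $f\sigma|_H$ a \emph{twisting map}, and its image a \emph{twist} of $H$. It is a twist of the pair $(H,L)$ if $\sigma$ fixes the finitely generated subgroup $L$ pointwise. The essential point is that \emph{a twist of $H$ lies in every internal subgroup which contains $H$}.

\begin{definition}
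A pair $(H,L)$ with $L\ne1$ is taut if $H$ is freely indecomposable relative to $L$ and all the twisting maps of the pair are injective.
\end{definition}

The next two results are the shortening argument with several parameter subgroups, and the Rips machine, in nonstandard language.

\begin{theorem}\cite[Sections 5 and 9--12]{Sel1}\label{Short}
Let $V\le\F$ be finitely generated, and freely indecomposable relative to non trivial finitely generated subgroups $K_1,\dots,K_k$. There is $\sigma\in{}^*\Aut(V)$, acting on each $K_j$ as a conjugation, whose twisting map is either non injective or has image of size $\preceq\max_js(K_j)$. If $k=0$ and $V$ is not cyclic, some twisting map is non injective.
\end{theorem}

\begin{theorem}\cite{Sel1,Guirardel}\label{Rips}
Let $H\le\F$ be finitely generated and of infinite size. Rescaling the Cayley tree by $s(H)$ gives a non trivial action of $H$ on a real tree. If $H$ is freely indecomposable relative to an elliptic subgroup, the minimal subtree is a graph of actions with simplicial, axial and surface components.
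\end{theorem}

\begin{lemma}\label{Tree}
Let $Q\le\F$ be finitely generated, with $s(Q)\preceq\lambda$ and $\lambda>0$. Suppose $Q$ is normal of finite index in an abstract group $\Delta$. Call a subgroup of $Q$ small if its size is $\ll\lambda$. Then $\Delta$ acts without inversions on a tree so that:
\begin{itemize}
\item the groups $Q_e$, for $e$ an edge, are abelian and small;
\item if a vertex group $Q_y$ is not small, it is abelian, or it is the group of a compact hyperbolic surface whose peripheral structure is preserved by $\Delta_y$;
\item vertices whose groups are not small are pairwise non adjacent.
\end{itemize}
\end{lemma}

\begin{proof}
Take a Stallings--Dunwoody decomposition of $\Delta$ over finite groups. An infinite vertex group meets $Q$ in a one-ended limit group $Q_1$. The canonical abelian JSJ tree of $Q_1$, relative to non cyclic abelian subgroups, is invariant under automorphisms \cite{GL}. So we can use it to refine the decomposition. Its rigid vertex groups and its edge groups are elliptic in the real tree given by Theorem \ref{Rips} for $Q_1$ (see \cite{Sel1}), hence they are small. Finally, subdivide all the edges.
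\end{proof}

\section{Towers}\label{Towers}

\subsection{Floors}

\begin{definition}
Let $M$ be a group whose finitely generated subgroups are limit groups. A floor over $M$ is one of the following groups, where $C$ is the centralizer of a non trivial element of $M$:
\begin{itemize}
\item a free floor $M*\Z$;
\item an abelian floor $M*_C(C\times\Z)$;
\item a rational floor $M*_CD$, where $D$ is abelian and $D/C\simeq\Q$;
\item a surface floor $M[\Sigma]$, obtained by gluing all the boundary components of a compact connected surface $\Sigma$ to non trivial elements of $M$. Here $\partial\Sigma\neq\emptyset$, the surface is a punctured torus or has $\chi(\Sigma)\le-2$, and some retraction onto $M$ sends $\pi_1(\Sigma)$ to a non abelian group.
\end{itemize}
An ordinary tower over $M$ is built by finitely many free, abelian and surface floors. A rational tower is built by finitely many free, rational and surface floors.
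\end{definition}

A morphism defined on a tower is \emph{admissible} if it kills none of the groups $C$ along which floors are attached. A rational floor is a directed union of abelian floors. We use the following properties of a tower $W$ over $M$.

\begin{itemize}
\item[(T1)] If $M$ is non abelian, it is existentially closed in $W$. Indeed, ordinary floors are discriminated by their retractions \cite{Sel1,CG}.
\item[(T2)] If $M\le M_1$, attaching the same floors to $M_1$ gives a tower $W_1$ over $M_1$ which contains $W$. Here $D$ is replaced by its abelian pushout with the new centralizer. An admissible morphism $W\to\F$ and a morphism $M_1\to\F$ which agree on $M$ extend to an admissible morphism on $W_1$. This follows floor by floor from normal forms and commutative transitivity.
\item[(T3)] Suppose $W$ is rational, $C=C_M(c)$ and $C'=C_W(c)$ with $c\ne1$. Then $C'/C\simeq\Q^k$ for some $k$, and $W$ is a rational tower over $M*_CC'$. Indeed, a centralizer grows only in the rational floors attached to its conjugates, and these can be attached first.
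\end{itemize}

\subsection{Closed subgroups}

\begin{definition}
Let $M\le N\le\F$. Let $H\le N$ and $L\le H\cap M$ be finitely generated. The pair $(H,L)$ is resolved over $M$ if the inclusion of $H$ factors as
$$H\stackrel{\iota}{\longrightarrow}W\stackrel{\pi}{\longrightarrow}N,$$
where $W$ is a rational tower over $M$, the map $\iota$ is the identity on $L$, and $\pi$ is admissible and is the identity on $M$. We say that $M$ is closed in $N$ if all such pairs are resolved.
\end{definition}

It suffices to check this for a cofinal family of subgroups $L$. A non abelian closed subgroup is existentially closed, by (T1). If $M$ is closed in $N$ and $c\in M\setminus\{1\}$, then $C_N(c)/C_M(c)$ is torsion-free and divisible, by (T3).

The next lemma is Sela's completion of a resolution \cite{Sel2}, with attention paid to the subgroup in which everything takes place.

\begin{lemma}\label{Complete}
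Let $N$ be internal, and let $H$ be freely indecomposable relative to $L$. If a twist $(H',L)$ of $(H,L)$ is resolved over $M$, so is $(H,L)$.
\end{lemma}

\begin{proof}
By (T2) it is enough to resolve $(H,L)$ over $H'$. If $L=1$ and $H$ is a closed surface group, cutting along a non separating curve shows that $H'*H*\Z$ is a tower over $H'$, and we are done.

Otherwise take the abelian JSJ decomposition of $H$ relative to $L$, with every edge having exactly one abelian endpoint. If $L$ is abelian and non trivial, let $C_H(L)$ be one of the abelian vertex groups. The \emph{peripheral subgroup} of an abelian vertex group is the root closure of the subgroup generated by the incident edge groups, and by $L$ if it lies there. Cut each punctured Klein bottle along its non separating two-sided curve. Regard pairs of pants and twice punctured projective planes as rigid. Let $\Pi\supseteq H$ be the path group, generated by the vertex groups and one letter for each edge, and based at the vertex containing $L$.

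A finite index subgroup of $\Aut(H/L)$ is induced by automorphisms of $\Pi$ of the following kind \cite{GLAut}. They fix the rigid vertex groups and the peripheral subgroups, preserve the other vertex groups, and multiply each edge letter by elements of the adjacent non rigid vertex groups. Let $f'=f\sigma$ be the twisting map. Multiplying $\sigma$ by a standard automorphism does not change $H'$, so we may assume that $\sigma$ is internally of this kind. Extend $f'$ to $\Pi$ with values in $H'$, and extend $f$ to $\Pi$ as $f'\sigma^{-1}$. Its values lie in $N$. It agrees with $f'$ on rigid vertex groups and peripheral subgroups, and we account for the other generators by floors.

Let $Z$ be an abelian vertex group. Consider the values of $f$ on a basis of a complement of its peripheral subgroup, and the discrepancies between $f$ and $f'$ on the edges from $Z$ to rigid vertices. Each such element $\tau$ is a product of nonstandard powers of generators of $f'(Z)\neq1$. Reducing the exponents modulo $k$ gives $c_k\in f'(Z)$ such that $\tau c_k^{-1}$ is a $k$-th power in $N$. Let $C$ be the centralizer of $f'(Z)$ in the tower built so far. In additive notation, the subgroup
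$$D=\gen{C,\ (t-c_k)/k\ :\ k\ge1}\le\Q\otimes(C\oplus\Z t)$$
defines a rational floor, and $t\mapsto\tau$ extends to it.

Finally, the restrictions of $f$ and $f'$ to a surface group and its edge letters solve the same quadratic equation over $H'$. The map $f'$ is non abelian on the surface group and non trivial on its boundary, because $f$ is. So the restriction of $f$ factors through a surface floor and a free floor, the latter for the position of the base point. Thus $f$ factors through a rational tower over $H'$.
\end{proof}

\begin{lemma}\label{Reduce}
Let $N$ be internal, $M\le N$, and let $L\le M$ be non trivial and finitely generated. If every taut pair $(H,L)$ in $N$ has a twist which is resolved over $M$, then every pair $(H,L)$ in $N$ is resolved over $M$.
\end{lemma}

\begin{proof}
We treat the pairs $(H,L)$ and $(H,1)$ together, by induction on proper quotients. A pair $(\Z,1)$ is resolved by a free floor. If $H$ splits freely relative to the second member of the pair, resolve both factors and combine the towers by (T2). Otherwise, by the hypothesis or by Theorem \ref{Short}, some twist is resolved or is a proper quotient. Lemma \ref{Complete} then applies.
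\end{proof}

For example, $F$ is closed in $\F$. Indeed, if $L\le F$ is non abelian, a taut pair $(H,L)$ has a twist of standard size, and this twist lies in $F$.

\subsection{Envelopes}

A \emph{Diophantine} formula is a positive existential formula with constants in $F$. A \emph{scheme} in the variables $\bar s,\bar q$ is a finite list of ordinary floors, together with a tuple $\bar y$. The attaching elements, the retractions and $\bar y$ are given by fixed words in $F$, $\bar s$, $\bar q$ and the generators introduced before them. A \emph{rational completion} of an ordinary tower is obtained by enlarging each abelian floor to a rational floor, and carrying the higher floors along by (T2).

\begin{theorem}[Sela]\label{Envelope}
Let $\psi(\bar y,\bar q)$ be a $\forall\exists$ formula over $F$. There are finitely many triples $(X,E,\mathcal W)$ with the following properties.
\begin{enumerate}
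\item[(i)] $X(\bar s,\bar q)$ is the negation of a Diophantine formula. The formula $E$ is Diophantine, and defines an equivalence relation with boundedly many classes on each set $X(F,\bar q)$. Finally, $\mathcal W$ is a scheme.
\item[(ii)] Suppose $F\models\exists\bar y\,\psi(\bar y,\bar q)$. Then for some triple and some $E$-class in $X(F,\bar q)$, every $\bar s$ in the class turns $\mathcal W$ into a tower over $F$ which has a rational completion satisfying $\psi(\bar y,\bar q)$.
\end{enumerate}
\end{theorem}

This is the Diophantine envelope theorem \cite[Theorem 1.5]{Sel9} combined with the generalized Merzlyakov theorem \cite{Sel2}. Both are also presented, in terms of towers, in \cite{SklFCP,BS}. The translation is as follows. The set $X$ consists of the rigid or strictly solid specializations of the base of a graded completion. The $E$-classes are their families, whose number is bounded by \cite[Theorems 2.5 and 2.9]{Sel3}. The tower is the one which parametrizes the fiber over a family. Changing $\bar s$ within its family conjugates the attaching elements, and gives an isomorphic tower. The envelope theorem provides a fiber with a test sequence along which $\psi$ holds. The union of the closures through which a diagonal subsequence factors is a rational completion. By Merzlyakov's theorem it is existentially closed in the corresponding ultrapower of $F$, so it inherits $\psi$.

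\section{Closed subgroups are elementary}\label{Elementary}

In this section $M$ is a non trivial countable subgroup which is closed in $\F$. A \emph{point} of an ordinary floor over $M$ is a morphism $g$ to $\F$ which is the identity on $M$. Its \emph{scale} $\rho$ is the largest length of the image of a new generator. For each surface $\Sigma$ we fix such generators, and an arational measured foliation $\mathcal F_\Sigma$ which will be chosen in the proof of Lemma \ref{Exist}.

\begin{definition}
A point $g$ is generic if $\rho\gg|m|$ for all $m\in M$ and moreover:
\begin{itemize}
\item for a free floor whose generator is sent to $z$, every word which occurs at two different places in $z^{\pm1}$ has length $\ll\rho$;
\item for a surface floor, $\|g(\gamma)\|/\rho$ is infinitely close to $i(\gamma,\mathcal F_\Sigma)$ for all $\gamma\in\pi_1(\Sigma)$, and $g|_{\pi_1(\Sigma)}$ extends to no free group containing $\pi_1(\Sigma)$ properly with finite index.
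\end{itemize}
We let $M_g$ be the image of $g$, together with all the roots of elements of $g(C\times\Z)$ in the case of an abelian floor.
\end{definition}

The arguments of the next lemma go back to \cite{Merz,Sel2}.

\begin{lemma}\label{Generic}
If $g$ is generic, then $M_g$ is closed in $\F$. For a free or surface floor $g$ is injective. For an abelian floor, $M_g$ is a rational floor over $M$.
\end{lemma}

\begin{proof}
\emph{Abelian floors.} Let $C=C_M(c)$, and let $D$ be the root closure of $g(C\times\Z)$, so that $D/C\simeq\Q$. Every finite subset of $M_g$ lies in some $\gen{L,d}$, with $c\in L\le M$ finitely generated and $d\in D\setminus C$. Given $H\supseteq\gen{L,d}$, resolve $(H,L)$ over $M$. The root closure $D'$ of $\gen{C,\iota(d)}$ in $C_W(c)$ is mapped isomorphically onto $D$ by $\pi$. By (T3), $W$ is a rational tower over $M*_CD'$. The relations between $L$ and $d$ hold in $W$, so $M_g=M*_CD$. After identifying $D'$ with $D$, we have resolved $(H,\gen{L,d})$ over $M_g$.

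In the other two cases, let $L\le M$ be a non trivial finitely generated subgroup over which the floor is defined. Let $L'$ be generated by $L$ and the images of the new generators. By Lemma \ref{Reduce} and Theorem \ref{Short}, we need only consider groups $H\supseteq L'$ which are freely indecomposable relative to $L'$ and whose elements have length $\preceq\rho$. We shall factor the inclusion of $H$ through the same floor, attached to a finitely generated $H_0$ with $L\le H_0\le\F$. The first map will fix $L$ and send the new generators to their formal counterparts. For $H=L'$ this shows that $g$ is injective. In general, resolving $(H_0,L)$ over $M$ and applying (T2) resolves $(H,L')$ over $M_g$.

\emph{Free floors.} Take a triangular presentation of $H$ whose generators include $z$ and generators of $L$. Each relation gives a tripod, whose center cuts three generators. Divide $z$ into $k$ blocks of almost equal length, with $k$ standard, and consider the occurrences of blocks and their inverses in the generators. Distinct occurrences have overlap $\ll\rho$. So there are finitely many of them, and each cut point is interior to at most two. If $k$ is large, some block $w$ therefore has no occurrence which is cut. Insert a new letter $x^{\pm1}$ in the middle of each occurrence of $w^{\pm1}$. This respects the relations, fixes $L$, and sends $z$ to some $z'xz''$. The image lies in $H_0*\gen x=H_0*\gen{z'xz''}$ for a finitely generated $H_0\le\F$, and putting $x=1$ recovers the inclusion.

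\emph{Surface floors.} The condition on lengths makes $g$ injective on $\pi_1(\Sigma)$. In a free splitting of $H$ relative to $L$, the surface group and the stable letters fix the same vertex as $L$. Hence $H$ is freely indecomposable relative to $L$, and Theorem \ref{Rips} applies at the scale $\rho$. The minimal subtree of $\pi_1(\Sigma)$ is dual to $\mathcal F_\Sigma$. It is indecomposable, so it lies in a single component \cite{Guirardel}, which is necessarily dual to a surface $\Sigma'$. The boundary elements of $\Sigma$ are elliptic, hence peripheral in $\Sigma'$. So $\pi_1(\Sigma)$ has finite index in $\pi_1(\Sigma')$, and they are equal by genericity.

Collapse everything but the translates of this component. We get a splitting of $H$ with a surface vertex $\Sigma$ and one edge for each boundary component, in which $L$ fixes a non surface vertex $v$. A non trivial element fixes at most one non surface vertex. A boundary element has the form $ucu^{-1}$, with $c\in L$ and $u$ a stable letter or $1$, so its edge leads to $uv$. Therefore $H=H_v[\Sigma]$, with the given stable letters.
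\end{proof}

Say that $M$ is \emph{dense} in $M'\supseteq M$ if every formula over $M$ which holds in $\F$ of a tuple from $M'$ also holds in $\F$ of a tuple from $M$. This relation is transitive.

\begin{lemma}\label{Exist}
Suppose $M$ is non abelian. Every free, rational or surface floor over $M$ is isomorphic over $M$ to some $M_g$, with $g$ generic and $M$ dense in $M_g$. In the free case the new generator can be taken to realize $p_0|M$.
\end{lemma}

\begin{proof}
\emph{Free floors.} No proper definable subgroup contains $M$, so $p_0|M$ is finitely satisfiable in $M$ \cite{Wagner}. Finitely many left translates of any set in $p_0|M$ cover $\F$. Choose a word satisfying the small cancellation condition, and much longer than the translating elements and the elements of $M$. One of its translates lies in the set and still gives a generic point. We conclude by saturation.

\emph{Rational floors.} Take any $t\in D\setminus C$, and distinct $c_k\in C$ congruent to $t$ modulo $k!$-th powers. Let $p$ be a limit of the types of the $c_k$ over $M$ along a non principal ultrafilter. Each formula in $p$ has infinitely many solutions. By elimination of $\exists^\infty$ it has solutions longer than any given element of $\F$. So $p$ has a realization $\tau$ much longer than all elements of $M$. For $c\in C$, the element $ct^j$ has a $k$-th root in $D$ exactly when $c\tau^j$ has one in $\F$. Thus $t\mapsto\tau$ identifies the floor with $M_g$. Density holds because roots are unique and $M$ is root closed.

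\emph{Surface floors.} If $\chi(\Sigma)\le-2$, choose two essential simple curves $\gamma,\delta$ which meet twice in an essential four-holed sphere. On a punctured torus choose them meeting once. As retractions discriminate the floor, saturation gives an injective point $g_0$ in whose image $M$ is dense.

As in the previous case, let $t$ realize a limit of the types of the powers of $g_0(\gamma)$ over the image of $g_0$, and be much longer than all elements of this image. Let $g_1$ be obtained from $g_0$ by twisting along $\gamma$ by $t$. It is a limit of compositions of $g_0$ with Dehn twists. So it is injective, and $M$ is dense in its image. Its lengths, divided by $|t|$, are infinitely close to the intersection numbers with $\gamma$. Obtain $g_2$ from $g_1$ in the same way, by twisting along $\delta$.

We claim that $Q=g_2(\pi_1(\Sigma))$ has no proper overgroup $Q'\le\F$ of finite index. For the punctured torus this follows from the Euler characteristic. Otherwise, $Q'$ acts on the rescaled minimal subtree of $Q$, which is the tree dual to $\delta$. Since $Q$ is transitive on its edges, $g_2(\delta)$ is a $[Q':Q]$-th power. Now $g_2(\delta)$ is conjugate to $g_1(\delta)$. Up to a negligible part, this cyclic word consists of a long positive power and an equally long negative power of conjugates of one short element. A non trivial rotational symmetry of standard order would match long parts of the two powers, and make that element conjugate to its inverse. This proves the claim.

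Let $\alpha$ be a pseudo-Anosov homeomorphism of $\Sigma$ fixing the boundary, viewed as an automorphism of the floor. Along a subsequence, the length functions of the points $g_2\alpha^k$, divided by their scales, converge to that of an invariant foliation of $\alpha$. The limit is computed from intersection numbers with $\delta$, so it does not depend on $M$. We take it as $\mathcal F_\Sigma$. Saturation now gives the required point.
\end{proof}

By induction, every rational tower over a non abelian $M$ embeds in $\F$ through generic points, with closed image in which $M$ is dense. We call this a \emph{generic embedding}.

\begin{lemma}\label{Classes}
Suppose $F\le M$. Let $X$ and $E$ be as in Theorem \ref{Envelope}(i), and let $\bar q\in M$. Then every $E$-class in $X(\F,\bar q)$ meets $M$.
\end{lemma}

\begin{proof}
Given $\bar s\in X(\F,\bar q)$, resolve $(\gen{F,\bar q,\bar s},\gen{F,\bar q})$ by a tower $W$, and embed $W$ generically. Then $W$ is existentially closed in $\F$, so $\pi$ preserves the Diophantine formulas which hold in $\F$. Hence $\iota(\bar s)$ satisfies $X$. The union of the finitely many classes which meet $M$ is definable over $M$, and its complement in $X$ has no point in $M$. By density, $\iota(\bar s)$ is equivalent to some $\bar s_0\in M$. Applying $\pi$, so is $\bar s$.
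\end{proof}

\begin{theorem}\label{Criterion}
A countable non abelian closed subgroup $M$ of $\F$ is elementary.
\end{theorem}

\begin{proof}
Add two free floors by Lemma \ref{Exist}. By density and the Tarski--Vaught test, it is enough to show that the larger group is elementary. The two new generators have the type of a basis of $F$. So after an automorphism of the group $\F$ we may assume $F\le M$.

Let $\psi(\bar y,\bar q)$ be a $\forall\exists$ formula, and suppose that
\begin{itemize}
\item[$(*)$] if a tuple satisfies $\psi$ in a countable closed subgroup containing $F$, then it satisfies $\psi$ in $\F$.
\end{itemize}
We show that if $\bar q\in M$ and $\psi(\F,\bar q)\neq\emptyset$, then $\psi(\F,\bar q)$ meets $M$.

For a scheme $\mathcal W$, tuples $\bar s,\bar q$ and a number $R$, consider the following countable list of conditions on the values of the generators.
\begin{itemize}
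\item The relations of the floors hold, the attaching elements are non trivial, and the retractions have non abelian images.
\item The formula $\psi(\bar y,\bar q)$ holds.
\item Each floor satisfies the conditions for genericity, except that the first one is replaced by: $\rho\ge k(R+\ell)$ for all $k$, where $\ell$ is the largest length of a lower generator.
\end{itemize}
Suppose first that the data are standard, with $\bar s$ in the class given by Theorem \ref{Envelope}(ii). By $(*)$, a generic embedding of the rational completion over $F$ satisfies the whole list. So every finite part of the list is satisfied in $F$.

Now transfer this statement, and apply it to our $\bar q\in M$. By Lemma \ref{Classes} we may choose $\bar s\in M$. Take $R$ larger than the lengths of all elements of $M$, and realize the list by saturation. Roots are no longer than their powers, so each floor is generic over the group obtained from the previous ones by Lemma \ref{Generic}. We get a closed rational tower $W$ over $M$ and $\bar y\in W$ with $\F\models\psi(\bar y,\bar q)$. Since $W$ is existentially closed, $W\models\psi(\bar y,\bar q)$. Now embed $W$ generically. By $(*)$ the new image of $\bar y$ satisfies $\psi$ in $\F$, and density gives a solution in $M$.

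Universal formulas satisfy $(*)$, because the subgroups in question are existentially closed. What we have just proved for universal formulas is exactly $(*)$ for all $\forall\exists$ formulas. So the Tarski--Vaught test holds for $\forall\exists$ formulas. By quantifier elimination every definable set is a finite union of projections of $\forall\exists$ sets, and the test holds in general.
\end{proof}

\section{Taut pairs}\label{Taut}

Let $\M$ be a countable elementary substructure of $\U$, and put $M=\M\cap\F$. We call $h\in\F$ \emph{flat} if $h\in C_\F(c)M$ for some $c\in M\setminus\{1\}$. The inverse of a flat element is flat. We first identify the group $\widehat M$ generated by the flat elements.

\begin{lemma}\label{Amalgam}
Let $k\geq1$, let $b_j,c_j\in M$ with $c_j\ne1$, and let $t_j\in C_\F(c_j)\setminus M$. Suppose that $b_jc_{j+1}b_j^{-1}$ does not commute with $c_j$ for $1\le j<k$. Then $b_0t_1b_1\cdots t_kb_k\neq1$.

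Hence $\widehat M$ is the amalgam of $M$ with the groups $C_\F(c)$ over the groups $C_M(c)$, one for each conjugacy class of maximal abelian subgroups of $M$.
\end{lemma}

\begin{proof}
Suppose the product is trivial. Let $z_j$ be the eigenvalue of $t_j$ on an eigenline of $c_j$. The matrix entries give four Laurent polynomial equations in the $z_j$, with a standard number of terms and with coefficients in $\M$. Split each into minimal vanishing subsums. The $z_j$ lie in an internal multiplicative group of rank at most $k$ which belongs to $\M$.

The theorem of Evertse, Schlickewei and Schmidt \cite{ESS} bounds, in terms of $r$ and the rank only, the number of solutions of $\alpha_1x_1+\dots+\alpha_rx_r=1$ with no vanishing subsum in a subgroup of $(\mathbb C^\times)^r$ of finite rank. So the ratio of two monomials in the same subsum lies in an $\M$-definable set of standard finite size, and hence in $\M$. By elementarity there are $t_j'\in C_M(c_j)$ giving the same ratios. Then the elements $t_j'(t_jt_j'^{-1})^n$ solve the equation for every $n\in\Z$. This contradicts the big powers property.
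\end{proof}

\begin{proposition}\label{Flat}
Let $(H,L)$ be a taut pair, with $L$ generated by flat elements. Then some twist of $(H,L)$ is generated by flat elements.
\end{proposition}

The proof takes up the rest of this section.

\subsection{Five copies}

Let $\xi_1$ be a generating tuple of $H$. Extend it to a Morley sequence $\xi_1,\xi_2,\dots$ of a type, in the full structure $\U$, which is finitely satisfiable in $\M$. An object $y$ is \emph{local} if it is definable from $\M$ and $\xi_1$. We then write $y_i$ for the object defined in the same way from $\xi_i$. All the twists we perform will be local.

Let $P$ be the group generated by the $h_i$, for $h\in\F$ local and $i\le5$. As $T_{fg}$ is stable, indiscernible sequences are indiscernible sets in the language of groups. So the alternating group $S$ on five letters acts on $P$ by permuting indices. We work in $P\rtimes S$, and put $S_h=hSh^{-1}$ for local $h$.

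The group $\gen{S,S_h}\cap P$ is generated by the elements $h_ih_j^{-1}$. It is abelian if and only if $h$ is flat. One direction is clear. For the other, if $h_1=h_2$ then $h\in M$ by finite satisfiability. If not, $h_2h_3^{-1}$ is non trivial and commutes with $h_1h_2^{-1}$. Finite satisfiability then gives $m\neq m'$ in $M$ such that $mm'^{-1}$ commutes with $hm^{-1}$.

Call local elements $h,h'$ \emph{linked} if $h^{-1}h'$ is flat, that is, if $\gen{S_h,S_{h'}}\cap P$ is abelian. A set of local elements is \emph{connected} if it is connected for this relation. If $h$ and $h'$ are linked, the group $\gen{S_h,S_{h'}}$ is finitely generated, virtually abelian and perfect. So it fixes a point whenever it acts on a tree.

\begin{definition}
A stage consists of a local twist of $(H,L)$, again denoted $(H,L)$, and of the following data.
\begin{itemize}
\item A cocompact $H$-tree $U$ with finitely generated edge groups. It is bipartite between the orbit of a vertex $z$ and the other vertices, which we call pieces. The stabilizer $D$ of $z$ contains $L$ and is connected.
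\item For each edge $\epsilon$, with endpoint $hz$ say, a non empty connected set $\Omega_\epsilon\subseteq hD$ of marks. We require that $\Omega_{g\epsilon}=g\Omega_\epsilon$ for $g\in H$, and that $H_\epsilon$ has finitely many orbits in $\Omega_\epsilon$.
\end{itemize}
Put $J_\epsilon=\gen{H_\epsilon,S_\omega:\omega\in\Omega_\epsilon}\cap P$, which is finitely generated. The size of the stage is $\lambda=\max_\epsilon s(J_\epsilon)$.
\end{definition}

The first stage is the tree of $L*_LH$, with $D=L$ and with $L$ as the set of marks of the base edge.

We always delete the pieces of valence one. Every edge then separates two translates of $z$. Since $H$ is freely indecomposable relative to $L$, the edge groups are non trivial, and the group of each piece is freely indecomposable relative to its edge groups. If no edge is left, then $H=D$ is connected, and so it is generated by flat elements.

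We shall show that a stage which has edges can be followed by one of size $\ll\lambda$, using a twist which fixes $D$, and replacing $D$ by a group containing it. This proves the proposition. Indeed, for $\epsilon$ adjacent to $z$, the group $J_\epsilon$ lies in the group generated by the five copies of $D$, so later twists do not affect it. The sizes of all the earlier stages are thus sizes of subgroups of the group generated by the five copies of the current $H$. Lemma \ref{Scales} then bounds the number of stages.

\subsection{Shortening the pieces}

For a piece $v$ with group $V$, let $\Delta_v$ be generated by $V$ and the groups $S_\omega$, where $\omega$ runs over the marks of the edges at $v$. This group is finitely generated. Put $Q^v=\Delta_v\cap P$.

\begin{lemma}\label{Bounded}
After a local twist fixing $D$, we have $s(Q^v)\preceq\lambda$ for every piece $v$.
\end{lemma}

\begin{proof}
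We treat the orbits of pieces one at a time. An automorphism of $V$ which acts by conjugation on each incident edge group extends to $H$, fixing $D$ and acting by conjugation on pieces in other orbits. Among such internal automorphisms, choose definably one which minimizes the size of $V$. Let $p$ be a local vertex of the Cayley tree realizing this size.

Let $\epsilon$ run over representatives of the orbits of edges at $v$. For each, choose $u\in\Omega_\epsilon$, and put $K=u^{-1}H_\epsilon u$, $J=u^{-1}J_\epsilon u$ and $\Omega=u^{-1}\Omega_\epsilon$. Since $1\in\Omega$, the group $J$ is $S$-invariant, so it contains the five copies $K_i$. Tautness and Theorem \ref{Short} now show that $V_i$ moves $p_i$ by $\preceq\lambda$ for each $i\le5$.

We claim that there is a local vertex $o$ such that
\begin{equation}\label{One}
d(o_i,yo_j)\preceq\lambda\qquad\text{for all }y\in J\text{ and }i,j\le5.
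\end{equation}
Consider the non trivial elements of $J$ which commute with a non trivial local element. They include the non trivial elements of $K$, and those of $\gen{S_\omega,S_{\omega'}}\cap P$ for linked $\omega,\omega'\in\Omega$. Their axes are local.

Suppose two of them do not commute, and let $o$ be a point of the first axis closest to the second. The $i$-th copies of the two axes are again axes of non commuting elements of $J$. So each $o_i$ is at distance $\preceq\lambda$ from a point realizing $s(J)$, and (\ref{One}) follows.

Otherwise they all lie in one maximal abelian subgroup $C$ of $P$, and we show that $J\le C$. If all the groups $S_\omega$ are equal, then $J=K$. If not, connectedness shows that each of them normalizes a non trivial group $\gen{S_\omega,S_{\omega'}}\cap P\le C$, and so normalizes $C$. Hence $J$ normalizes $C$, and $J\le C$ by malnormality. The five copies of $K$ thus have the same axis, which belongs to $\M$ by finite satisfiability. Any $o\in M$ on this axis satisfies (\ref{One}).

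Next we arrange that
\begin{equation}\label{Two}
d(p_i,u_io_i)\preceq\lambda\qquad\text{for }i\le5.
\end{equation}
Both $u_i^{-1}p_i$ and $o_i$ are moved $\preceq\lambda$ by $K_i$. If $K$ is non abelian, this gives (\ref{Two}). If $K$ is abelian, take $k\in K\setminus\{1\}$. Both points are at distance $\preceq\lambda$ from the axis of $k_i$. The Dehn twist about $\epsilon$ by $k^m$ fixes $D$. Up to a common translation, it replaces $u$ by $uk^m$, and it does not change $V$ or the marks chosen on the other representative edges. So we get (\ref{Two}) by choosing definably an $m\in{}^*\Z$ which minimizes $d(u^{-1}p,k^mo)$.

Define a $P$-equivariant map on $P\rtimes S$ by $\Phi(gs)=gp_{s(1)}$. The group $\Delta_v$ is generated by $V$ and the groups $u(J\rtimes S)u^{-1}$. Let $s\in S$ and $i=s(1)$. For $h\in V$ we have $\Phi(sh)=h_ip_i$. For $y\in J$, $s'\in S$ and $j=ss'(1)$ we have
$$\Phi(s\,uys'u^{-1})=u_i\,s(y)\,u_j^{-1}p_j.$$
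Both points are at distance $\preceq\lambda$ from $p_i=\Phi(s)$, the second by (\ref{One}) and (\ref{Two}). By equivariance, right multiplication by a generator of $\Delta_v$ always changes $\Phi$ by $\preceq\lambda$. So every element of $Q^v$ moves $p_1$ by $\preceq\lambda$.
\end{proof}

\subsection{The next stage}

Fix a piece $v$ and write $Q=Q^v$. Let $T$ be the $\Delta_v$-tree of Lemma \ref{Tree}. Say that a mark $\omega$ \emph{fixes} a cell of $T$ if $S_\omega$ does. We make three observations.

\begin{itemize}
\item[(a)] \emph{Two marks which fix the same edge are linked.} This holds because $Q_e$ is abelian.

\item[(b)] \emph{Two marks which fix a vertex $y$ with $Q_y$ not small are linked.} This is clear if $Q_y$ is abelian. In the surface case, $S_\omega$ preserves the cyclic order on the boundary at infinity of $Q_y$ up to reversal. So it acts through a cyclic or dihedral group, and hence trivially. Thus $S_\omega$ centralizes $Q_y$, and $\gen{S_\omega,S_{\omega'}}\cap P$ lies in the center of $Q_y$.

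\item[(c)] \emph{The marks in $\Omega_\epsilon$ which fix a vertex $y$ form a connected set.} Join two of them by a path in $\Omega_\epsilon$. Consider a maximal run of marks on it which do not fix $y$. Their fixed trees have connected union, which lies in one branch of $T$ at $y$. The marks just before and just after the run both fix the first edge of this branch, so they are linked by (a).
\end{itemize}

For $\epsilon$ at $v$, the union of the fixed trees of the marks in $\Omega_\epsilon$ is an $H_\epsilon$-invariant subtree of $T$. Choose in it, equivariantly, a non empty cocompact $H_\epsilon$-subtree $T_\epsilon$. Choose also a cocompact $V$-subtree $T_v\subseteq T$ containing all the $T_\epsilon$. In $U$, replace each piece $v$ by $T_v$, and each edge $\epsilon$ by the cone on $T_\epsilon$ whose apex is the other endpoint of $\epsilon$. We obtain a simply connected cocompact $H$-complex $Z$ with finitely generated cell stabilizers.

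Call a vertex $y$ \emph{absorbed} if it lies in some $T_\epsilon$ and $Q_y$ is not small. From each $T_v$ remove the open edges of all the $T_\epsilon$, and the open stars of the absorbed vertices. The components $Y$ of what remains are the new pieces.

Let $U'$ be the following graph. Its vertices are the subtrees $Y$ and the components of $Z\setminus\bigcup Y$. It has one edge for each component of the link of each $Y$ in $Z$. As $Z$ is simply connected, $U'$ is a tree. It is cocompact. Its edge groups are finitely generated, since they act cocompactly on connected graphs with finitely generated stabilizers.

Every component of $Z\setminus\bigcup Y$ contains an apex, so these components form one orbit. Let $D'\supseteq D$ be the stabilizer of the one containing $z$. It is the union of the cosets $hD$ for the apexes $hz$ in this component. Absorbed vertices are not adjacent, so any two of these apexes are joined by a chain of cones, in which consecutive cones share their apex, an edge of their bases, or an absorbed vertex. By (a) and (b), $D'$ is connected.

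It remains to mark an edge $\epsilon'$ of $U'$. No edge of $Y$ lies in the base of a cone, so the link component $\epsilon'$ sits at a single vertex $y$ of $Y$. There are two cases.

\paragraph{Case 1} The component meets a cone. Then $y$ lies in some $T_\epsilon$ and is not absorbed, so $Q_y$ is small. For each edge $\epsilon$ whose cone meets the component, take the marks in $\Omega_\epsilon$ which fix $y$. Their union is $H_{\epsilon'}$-invariant, and it is connected by (c) and (a). As $H_{\epsilon'}$ is finitely generated, the union contains a non empty connected invariant subset $\Omega_{\epsilon'}$ with finitely many orbits. Then $J_{\epsilon'}\le Q_y$ is small.

\paragraph{Case 2} The component is a single point, given by an edge $e$ from $y$ to an absorbed vertex $y'\in T_\epsilon$. Choose $\omega\in\Omega_\epsilon$ fixing $y'$, and put $\Omega_{\epsilon'}=H_e\omega$. This set is connected by (b). The group $J_{\epsilon'}$ is generated by the $S_\omega$-conjugates of $H_e$. These are small, since they fix edges of $T$. They commute if $Q_{y'}$ is abelian, and they coincide in the surface case. So $J_{\epsilon'}$ is small.

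\medskip
In both cases the marks lie in the required coset of $D'$. Making the choices equivariantly, we obtain a stage of size $\ll\lambda$. This proves Proposition \ref{Flat}. \qed

\section{Test sets}\label{Tests}

We keep $\M$ and $M$ as in the previous section. Let $A$ be a non abelian internal subgroup of $\F$ with $A\cap M\neq1$. We do not assume that $A\in\M$. Put
$$X_A=\bigcup_{1\ne c\in A\cap M}A\cap C_\F(c)M\qquad\text{and}\qquad A^\flat=\gen{X_A}.$$
Note that $X_A$ contains $A\cap M$. Let $\widehat T$ be the Bass--Serre tree of $\widehat M$ given by Lemma \ref{Amalgam}, and let $x$ be the vertex fixed by $M$.

\begin{lemma}\label{Core}
Let $\M'\prec\U$ be countable, with $\M\subseteq\M'$ and $A\in\M'$. Then $A^\circ=\gen{X_A\cap\M'}$ is closed in $A$.
\end{lemma}

\begin{proof}
Let $1\ne c\in A\cap M$ and $m\in M$. By elementarity, if $A\cap C_\F(c)m$ is non empty then it meets $\M'$. So $A^\flat$ is generated by $A^\circ$ and the groups $C_A(c)$. Also $C_{A^\circ}(c)=C_A(c)\cap\M'$ is elementary in $C_A(c)$, so the quotient is a $\Q$-vector space. Lemma \ref{Amalgam}, applied to $\M'$, shows that $A^\flat$ is the amalgam of $A^\circ$ with these centralizers, one for each $A^\circ$-conjugacy class. Hence $A^\flat$ is a directed union of rational towers over $A^\circ$.

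Let $L\ne1$ be generated by finitely many elements of $X_A\cap\M'$, together with an element $c$ for each of them as in the definition of $X_A$. Such groups are cofinal in $A^\circ$. By Lemma \ref{Reduce}, it suffices to show that each taut pair $(H,L)$ in $A$ has a twist inside $A^\flat$. Proposition \ref{Flat} gives a twist $H'$ generated by flat elements. It lies in $A$, because $A$ is internal.

Let $H'$ act on $\widehat T$, and collapse the edges with non trivial stabilizer in $H'$. The group $L$ fixes the image of $x$. So does $H'$, as it is freely indecomposable relative to $L$. Let $h=tm$ be a flat generator of $H'$, with $t\in C_\F(c)$. If $t\in M$, then $h\in A\cap M$. If not, the segment from $x$ to $hx$ starts with the edge stabilized by $C_M(c)$, and this edge has been collapsed. So $A\cap C_M(c)\neq1$. In both cases $h\in X_A$.
\end{proof}

\begin{lemma}\label{Iso}
Let $A_1,A_2$ be non abelian internal subgroups with $A_1\cap M=A_2\cap M=K\neq1$. Suppose that they induce the same conjugacy relation on $K$. Then there is an isomorphism $A_1^\flat\to A_2^\flat$ which is the identity on $K$.
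\end{lemma}

\begin{proof}
Let $A$ be either group. Consider the edges of $\widehat T$ at $x$ whose stabilizers meet $K$ non trivially. Each element of $X_A$ either fixes $x$, or moves it across one such edge and an $A^\flat$-translate of another. So the $A^\flat$-translates of these edges form a subtree.

The quotient graph of groups has a vertex with group $K$, and one edge with group $C_K(c)$ for each conjugacy class of maximal abelian subgroups of $K$. Its other vertices have groups $C_A(c)$. For $c,c'\in K\setminus\{1\}$, any element of $A$ conjugating $c'$ into $C_\F(c)$ lies in $C_\F(c)M$ by elementarity, and hence in $X_A$. So the edges of $c$ and $c'$ have the same abelian endpoint if and only if $c'$ is conjugate in $A$ into $C_\F(c)$. The conjugate of $c'$ in $C_\F(c)$ is unique, so it lies in $M$, and hence in $K$. It follows that the graph, and the maps from the edge groups to the groups $C_K(c)\le C_A(c)$, are the same for $A_1$ and $A_2$.

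Finally, $C_{A_1}(c)$ and $C_{A_2}(c)$ are internal models of the theory of $(\Z,+)$, and the countable group $C_K(c)$ is pure in both. This theory eliminates quantifiers down to divisibility. So the identity of $C_K(c)$ is an elementary map, and extends to an isomorphism. The two graphs of groups are therefore isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
It suffices to treat the group $F$. Indeed, a countable free group embeds in $F$, and test sets restrict to subgroups. In an arbitrary free group, two subgroups showing that a finite set is not a test set can be replaced by finitely generated free factors. Closing under such witnesses reduces the question to a countable subgroup.

Suppose no bound exists. By saturation there is $\bar a\in\F$ such that no standard finite set is a test set for $\phi(\bar a)$ with respect to internal subgroups. The tuple $\bar a$ is non trivial, since $T_{fg}$ is complete. Choose $\M$ containing $\bar a$. By saturation again, there are internal subgroups $A_1,A_2$ containing $\bar a$ which satisfy the hypotheses of Lemma \ref{Iso} and disagree on $\phi(\bar a)$.

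Let $\theta$ be the isomorphism given by that lemma. Taking the union of a countable elementary chain, we find $\M'$ containing $\M$, $A_1$ and $A_2$ such that $\theta(A_1^\circ)=A_2^\circ$. By Lemma \ref{Core}, $A_i^\circ$ is closed in $A_i$, and $A_i$ is isomorphic to $\F$. By Lemma \ref{Generic}, the group $A_i^\circ*\Z$ embeds in $A_i$ over $A_i^\circ$ as a closed subgroup. It is non abelian, so it is elementary by Theorem \ref{Criterion}. Therefore
$$A_1\models\phi(\bar a)\iff A_1^\circ*\Z\models\phi(\bar a)\iff A_2^\circ*\Z\models\phi(\bar a)\iff A_2\models\phi(\bar a),$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $B$ be a test set with at most $n$ elements.

(i) Let $k=|A\cap B|$, and let $l$ be the number of $A$-conjugacy classes meeting $A\cap B$. Both $k$ and $k-l$ lie between $0$ and $n$, and neither decreases along a chain. One of them increases whenever the truth value changes.

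(ii) Generate $K$ by $\bar a$, the set $B$, two non commuting elements, and at most $n$ elements which realize all the conjugacies between elements of $B$.

(iii) Obtain $B'$ by adding to $B$ one conjugator for each conjugate pair of non trivial elements of $B$. Centralizers are cyclic, so a root closed subgroup containing such a pair and one conjugator contains all the conjugators. Hence $A\cap B'$ determines the truth value. If $\gen{\bar a}$ is non abelian, a minimal root closed $A$ satisfying $\phi(\bar a)$ is then the root closure of $\gen{\bar a,A\cap B'}$.

(iv) Let $z$ be a large power of an element which does not commute with $a$. Then $a$ is primitive in $A'=\gen{a,z}$, and $A'\cap B=\gen a\cap B$. Distinct powers of $a$ are never conjugate. So any $A$ which misses $B\setminus\gen a$ agrees with $A'$, and satisfies $\phi(a)$.
\end{proof}

\begin{remark}
Membership alone does not suffice. In the free group on $x,y$, let $\bar a=(x^N,y^{-1}x^Ny)$, and let $\phi$ say that the two entries are conjugate. This fails in $\gen{\bar a}$, and holds in $A_k=\gen{x^N,x^ky}$ for $0\le k<N$. The Stallings graphs show that any two of the $A_k$ meet exactly in $\gen{\bar a}$. So a set with fewer than $N$ elements has the same intersection with $\gen{\bar a}$ as with some $A_k$.
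\end{remark}

\begin{remark}
Kharlampovich and Natoli \cite{KN} found tuples in a free group which have the same existential type but lie in different automorphism orbits. By homogeneity \cite{PS}, some formula $\phi$ separates them. A model with a realization of either type embeds in a model in which that tuple realizes the other type. Repeating this gives a chain of models of $T_{fg}$ along which $\phi$ changes its truth value infinitely often. Corollary \ref{Cor}(i) shows that no such chain consists of finitely generated free groups. In particular, in a non abelian locally free group, the types of a tuple in larger and larger finitely generated subgroups always converge to a complete type of $T_{fg}$.
\end{remark}

\end{document}
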